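# C⁰ conjugacy rigidity of two-step nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact two-step Riemannian nilmanifold is isometric to every compact nilmanifold whose geodesic flow is topologically conjugate to its own. This answers a question of Eberlein and of Gordon and Mao. The second manifold need not be assumed to be a nilmanifold: it may be any closed Riemannian manifold with at least as many Killing fields as the first. The main step shows that the almost inner derivation attached to a conjugacy is inner.

## 1. Introduction

Two closed Riemannian manifolds $M,M'$ have *$C^k$-conjugate geodesic flows* if there is a $C^k$ diffeomorphism $F:SM\to SM'$ of their unit tangent bundles (a homeomorphism if $k=0$) such that $F\circ\varphi^t=\varphi^t\circ F$ for all $t$. Here $\varphi^t$ denotes either geodesic flow. Conjugacy does not imply isometry in general, as Weinstein showed using Zoll surfaces.

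A *compact Riemannian nilmanifold* is a quotient $\Gamma\backslash N$, where $N$ is a simply connected nilpotent Lie group with a left-invariant metric and $\Gamma$ is a lattice. It is *two-step* if $[N,N]$ is nontrivial and central.

**Question** (Eberlein [E], Gordon–Mao [GM]). Are two compact two-step nilmanifolds with conjugate geodesic flows isometric?

### Previous results

Eberlein [E] proved that the marked length spectrum determines a two-step nilmanifold up to replacing $\Gamma$ by $\Phi(\Gamma)$. Here $\Phi$ is a *$\Gamma$-almost inner* automorphism, meaning that $\Phi(\gamma)$ is conjugate in $N$ to $\gamma$ for each $\gamma\in\Gamma$. Almost inner automorphisms produce the nontrivial isospectral deformations of Gordon and Wilson [GW]. So neither the marked length spectrum nor the Laplace spectrum can decide the question.

A positive answer was known in the following cases.

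* **Symplectic conjugacies:** all two-step nilmanifolds (Gordon, Mao and Schueth [GMS]).
* **$C^2$ conjugacies:** generic two-step nilmanifolds, and those "strongly in resonance" [GM].
* **$C^0$ conjugacies:** manifolds of Heisenberg type, and a class defined by a restriction on almost inner derivations [GM]. Fanaï added further classes, including manifolds strongly in resonance that satisfy a uniformity condition [F1, F2].

See also [FH]. For differentiable conjugacies, Croke and Kleiner [CK] proved rigidity of closed manifolds with a parallel vector field, which covers nilmanifolds with a Euclidean factor. To our knowledge the general question has remained open, even for $C^\infty$ conjugacies.

### New results

**Theorem A.** *Let $M$ be a compact two-step Riemannian nilmanifold. Every compact Riemannian nilmanifold whose geodesic flow is $C^0$-conjugate to that of $M$ is isometric to $M$.*

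We prove a stronger statement. Let $\mathfrak c$ be the centre of the Lie algebra of $N$. It is the Lie algebra of Killing fields of $M=\Gamma\backslash N$.

**Theorem B.** *Let $M=\Gamma\backslash N$ be a compact two-step Riemannian nilmanifold. Let $M'$ be any closed connected smooth Riemannian manifold with $\dim\operatorname{Isom}(M')\ge\dim\mathfrak c$. If $F:SM\to SM'$ is a $C^0$ conjugacy of the geodesic flows, then there is an isometry $M\to M'$ inducing the same isomorphism of fundamental groups as $F$.*

For example, a Heisenberg manifold is determined by its geodesic flow among all closed Riemannian manifolds with a nonzero Killing field. Also, non-isometric members of a two-step Gordon–Wilson deformation never have conjugate geodesic flows.

Section 8 extends both theorems to infranilmanifolds. We do not settle the case where $M$ has step three or more, nor whether the hypothesis on Killing fields can be removed.

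### Method

A derivation $D$ of a Lie algebra $\mathfrak n$ is *almost inner* if $Dx\in[\mathfrak n,x]$ for every $x$. Serganova and Vaintrob [SV, §5] study such derivations by restricting them to a reductive Lie algebra, where complete reducibility turns pointwise triviality into triviality. One step of our proof resembles this strategy, although we use none of their results.

A nilpotent Lie algebra has no useful reductive part, but a metric supplies a substitute: the compact Lie algebra generated by the skew-symmetric operators $j(Z)$ of Section 2. Nearly horizontal geodesics turn slowly along the orbits of this algebra. We show that a conjugacy forces the relevant almost inner derivation to be the coboundary of a continuous function on a sphere. Projecting that function onto the linear functions shows that the derivation is inner.

No derivative of the conjugacy is needed, because the uncontrolled error term has a sign. This gives an inequality, and reversing the direction of turning gives equality.

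The pointwise formula (7) below is, for two nilmanifolds, essentially due to Gordon and Mao [GM, Proposition 2.10]. The use of geodesics close to a distinguished family of lines is in the spirit of [CK].

## 2. Preliminaries

Let $g$ be the metric of $N$ and let $\mathfrak n$ be its Lie algebra. Put $\mathfrak z=[\mathfrak n,\mathfrak n]\subset\mathfrak c$ and $\mathfrak v=\mathfrak z^\perp$. Then $b=\dim\mathfrak v\ge2$ and $m=\dim N\ge3$. Let $S$ and $\Sigma$ be the unit spheres of $\mathfrak n$ and $\mathfrak v$. For $Z\in\mathfrak z$ define $j(Z)\in\mathfrak{so}(\mathfrak v)$ by
$$\langle j(Z)x,y\rangle=\langle Z,[x,y]\rangle .$$

We identify $N$ with $\mathfrak v\oplus\mathfrak z$ by the exponential map, so that
$$(X,U)(A,B)=\bigl(X+A,\;U+B+\tfrac12[X,A]\bigr).$$
Thus $\mathfrak z$ and $\mathfrak c$ are subgroups of $N$.

We identify tangent spaces with $\mathfrak n$ by left translation, so $SN=N\times S$ and $SM=M\times S$. A curve $(X(t),U(t))$ then has velocity $(\dot X,\dot U-\frac12[X,\dot X])$. Consequently, if $n(t)$ has velocity $(x,\zeta)$, the curve $n(t)\cdot(A(t),B(t))$ has velocity
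$$\bigl(x+\dot A,\;\; \zeta+[x,A]+\dot B-\tfrac12[A,\dot A]\bigr). \tag{1}$$

We use four published results.

**Fact 1** (Malcev; see [R, Chapter II]). The groups $\Gamma\cap\mathfrak z$ and $\Gamma\cap\mathfrak c$ are lattices in $\mathfrak z$ and $\mathfrak c$, and the latter is the centre of $\Gamma$. The image $L$ of $\Gamma$ in $N/\mathfrak z=\mathfrak v$ is a lattice. An isomorphism between lattices of simply connected nilpotent Lie groups extends uniquely to the groups.

**Fact 2** ([E]; see [GM, Lemma 1.7]). The geodesics of $N$ are the curves whose velocity $(x(t),\zeta)$ has $\zeta$ constant and $\dot x=j(\zeta)x$. In particular, $\varphi^t(n,x)=(n\exp(tx),x)$ for $x\in\Sigma$.

**Fact 3** (Green [AGH]). If the linear flow in direction $x\in\Sigma$ is minimal on $\mathfrak v/L$, then the flow $\Gamma n\mapsto\Gamma n\exp(tx)$ is minimal on $M$. We call such $x$ *irrational*. They are dense in $\Sigma$.

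**Fact 4** (Burago–Ivanov [BI], in the form given by Lebedeva [L]). A closed Riemannian manifold without conjugate points whose fundamental group has polynomial growth is flat.

Along a unit speed geodesic $(X(t),U(t))$ of $N$ with velocity $(x(t),\zeta)$, we have
$$\frac{d}{dt}\bigl(\langle X,x\rangle+2\langle\zeta,U\rangle\bigr)
=|x|^2+\langle\zeta,[x,X]\rangle+2|\zeta|^2+\langle\zeta,[X,x]\rangle
=1+|\zeta|^2. \tag{2}$$

In Sections 3–7 we assume the hypotheses of Theorem B. Since $SM$ and $SM'$ are homeomorphic, $\dim M'=m\ge3$. Hence $F$ identifies $\pi_1(M')=\pi_1(SM')$ with $\Gamma$. Let $Y$ be the universal cover of $M'$. We lift $F$ to a $\Gamma$-equivariant conjugacy
$$F:N\times S\to SY,$$
and write $f(u)\in Y$ for the footpoint of $F(u)$.

We must construct a $\Gamma$-equivariant isometry between $N$ and $Y$.

## 3. The centre acts on $Y$

**Lemma 1.** *The action of $\Gamma$ on $Y$ extends to a smooth, free, isometric action of the subgroup $\Delta=\Gamma\mathfrak z$ of $N$.*

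*Proof.* Consider the group of isometries of $Y$ that cover elements of $\operatorname{Isom}_0(M')$, and let $G$ be its identity component. Then $G$ commutes with $\Gamma$, so $G\cap\Gamma\subset\mathfrak c$. The quotient $G/(G\cap\Gamma)=\operatorname{Isom}_0(M')$ is compact, and $\dim G\ge\dim\mathfrak c$.

Fix an irrational $x\in\Sigma$, and let $h\in G$. The homeomorphism $\hat h=F^{-1}\circ dh\circ F$ of $N\times S$ commutes with $\Gamma$ and with the flow. Write the footpoint of $\hat h(n,p)$ as $n\,a_h(n,p)$. The function $a_h$ is continuous and $\Gamma$-invariant, hence bounded.

Thus $\hat h$ sends the geodesic $n\exp(tx)$ to a unit speed geodesic $n\exp(tx)a(t)$ with $a(t)$ bounded. Let $(e^{tj(\eta)}y,\eta)$ be its velocity. Its $\mathfrak v$-coordinate is $tx+O(1)$, so the time average of $e^{tj(\eta)}y$ is $x$. This average is the orthogonal projection of $y$ onto $\ker j(\eta)$. Since $|y|^2+|\eta|^2=1=|x|^2$, we get $y=x$ and $\eta=0$. Therefore
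$$a(t)=\exp(-tx)\,a(0)\exp(tx)=a(0)+t[a(0),x].$$
Being bounded, $a(t)$ is constant. By Fact 3, $a_h(n,x)=\alpha(h)$ does not depend on $n$. We have shown that
$$\hat h(n,x)=(n\alpha(h),x),\qquad h\,f(n,x)=f(n\alpha(h),x). \tag{3}$$

The map $\alpha:G\to N$ is a continuous anti-homomorphism, and it is the identity on $G\cap\Gamma\subset\mathfrak c$. Its image in the vector group $N/\mathfrak c$ is therefore a compact subgroup, hence trivial. So $\alpha$ is a homomorphism $G\to\mathfrak c$.

We claim that $f(\cdot,x):N\to Y$ is onto. It covers a map $M\to M'$ inducing an isomorphism of fundamental groups. Since $M$ is aspherical, this map has a left homotopy inverse. It therefore has nonzero degree modulo 2, and is onto. Equivariance gives the claim.

By (3) and the claim, $\alpha$ is injective. Since $\dim G\ge\dim\mathfrak c$, it is an isomorphism of Lie groups. Thus $\mathfrak c$ acts isometrically on $Y$ and commutes with $\Gamma$. Again by (3) and the claim, the two actions agree on $\Gamma\cap\mathfrak c$. They therefore define an action of $\Delta$.

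Suppose $\delta\in\Delta$ fixes a point $o\in Y$. Write $\delta^k=\gamma_kz_k$, with $\gamma_k\in\Gamma$ and $z_k$ in a fixed compact subset of $\mathfrak z$. The points $\gamma_k^{-1}o=z_ko$ stay in a compact set, so the $\gamma_k$ take finitely many values. The powers of $\delta$ are thus bounded in $N$, which forces $\delta=e$. ∎

It follows that the torus $\mathfrak z/(\Gamma\cap\mathfrak z)$ acts freely and isometrically on $M'$. The quotient is a closed Riemannian manifold $Q$ of dimension $b$. Its universal cover is $\widetilde Q=Y/\mathfrak z$, with deck group $\Delta/\mathfrak z=L$.

The projection $\pi:Y\to\widetilde Q$ is a principal $\mathfrak z$-bundle and a Riemannian submersion. We call a tangent vector *horizontal* if it is orthogonal to the fibre.

## 4. The base is flat

Put $P=\pi\circ f:N\times S\to\widetilde Q$. For $u\in N\times S$, let $X(u)$ be the $\mathfrak v$-coordinate of its footpoint. Both $P$ and $X$ are equivariant with respect to $\Gamma\to L$.

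**Lemma 2.** *There is an $L$-equivariant isometry $\widetilde Q\cong\mathfrak v$. For $u=(n,x)\in N\times\Sigma$, the vector $F(u)$ is horizontal, and under this isometry $P(\varphi^tu)=P(u)+tx$.*

*Proof.* The preimage under $P$ of a compact set is compact modulo $\Gamma\cap\mathfrak z$, so $X$ is bounded on it. By equivariance and compactness of $Q$, there is a constant $C$ such that $P(u)=P(w)$ implies $|X(u)-X(w)|\le C$.

Given $u,u'$, lift a minimizing geodesic from $P(u)$ to $P(u')$ to a horizontal geodesic of $Y$. Under $F^{-1}$ it corresponds to a geodesic of $N$ of the same length, along which $|\dot X|\le1$. Hence
$$|X(u)-X(u')|\le\operatorname{dist}(P(u),P(u'))+2C. \tag{4}$$

For $u\in N\times\Sigma$ and $t\ge0$, define
$$\delta_t(u)=t-\operatorname{dist}(P(u),P(\varphi^tu)).$$
This descends to a continuous function on $M\times\Sigma$. It is nonnegative because $\pi$ does not increase lengths, and it is at most $2C$ by (4). The triangle inequality gives
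$$\delta_{s+t}(u)\ge\delta_s(u)+\delta_t(\varphi^su).$$

Integrate against the product of normalized Haar measure on $M$ and normalized round measure on $\Sigma$. This measure is flow-invariant and has full support. We obtain $k\int\delta_t\le\int\delta_{kt}\le2C$ for every $k\ge1$, so $\delta_t\equiv0$. Thus $t\mapsto P(\varphi^tu)$ is a globally minimizing unit speed geodesic. In particular, $F(u)$ is horizontal.

So $F$ maps $M\times\Sigma$ injectively into the bundle of horizontal unit vectors of $M'$. Both spaces are closed connected manifolds of dimension $m+b-1$. By invariance of domain, the map is onto. Hence every geodesic of $\widetilde Q$ is globally minimizing, and $Q$ has no conjugate points. As $\pi_1(Q)=L\cong\mathbb Z^b$, Fact 4 shows that $Q$ is flat.

By Bieberbach's theorem, a finite index subgroup of $L$ acts on $\widetilde Q$ as a lattice of translations. Every element of $L$ commutes with this subgroup, so it is itself a translation. We may therefore identify $\widetilde Q$ affinely and $L$-equivariantly with $\mathfrak v$, equipped with some Euclidean norm $|\cdot|'$.

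The function $P-X$ is now $\Gamma$-invariant, hence bounded. For $u=(n,x)\in N\times\Sigma$, the straight line $P(\varphi^tu)$ therefore has velocity $x$. It has unit speed, so $|x|'=1$. Thus the two norms agree. ∎

Both $N\to\mathfrak v$ and $Y\to\mathfrak v$ are principal $\mathfrak z$-bundles with compatible actions of $\Delta$. The $\mathfrak z$-equivariant bijections between corresponding fibres form a bundle of affine spaces over $\mathfrak v$, which descends to $\mathfrak v/L$. A partition of unity gives a smooth section. This section is a $\Delta$-equivariant diffeomorphism $N\to Y$ covering the identity of $\mathfrak v$.

From now on we take $Y=N$, with a $\Delta$-invariant metric $g'$. At the point $(X,U)$, this metric has the form
$$|(y,\eta)|_{g'}^2=|y|^2+W_X(\eta-\psi_Xy). \tag{5}$$
Here $\psi_X:\mathfrak v\to\mathfrak z$ is the linear map whose graph is the horizontal space, and $W_X$ is a positive definite quadratic form on $\mathfrak z$. Both are smooth and $L$-periodic in $X$.

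For $u=(n,p)$ write
$$f(u)=n\cdot(A(u),B(u)). \tag{6}$$
The functions $A$ and $B$ are continuous and $\Gamma$-invariant, so they descend to bounded, uniformly continuous functions on $SM$. They are smooth along each orbit of the flow, because geodesics of both metrics are smooth.

## 5. An almost inner derivation

By Lemma 2, $A=P-X$ is constant along the orbits in $M\times\Sigma$. By Fact 3, $A(n,x)$ is independent of $n$ for irrational $x$, and by continuity this holds for all $x\in\Sigma$. So
$$A(n,x)=A_0(x)\qquad(x\in\Sigma)$$
for a continuous map $A_0:\Sigma\to\mathfrak v$.

**Lemma 3.** *We have $\psi=D+d\beta$, where $\beta:\mathfrak v/L\to\mathfrak z$ is smooth and $D:\mathfrak v\to\mathfrak z$ is a linear map satisfying*
$$Dx=[x,A_0(x)]\qquad(x\in\Sigma). \tag{7}$$

*Proof.* Let $x\in\Sigma$ and $n=(X,U)$. The image of the geodesic $n\exp(tx)$ is horizontal. By (1), this says
$$\psi_{X+A_0(x)+tx}\,x=[x,A_0(x)]+\dot B .$$
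Since $B$ is bounded and $X$ is arbitrary,
$$\frac1R\int_0^R\psi_{X+tx}\,x\;dt\longrightarrow[x,A_0(x)]\qquad(R\to\infty),$$
uniformly in $X$.

Expand $\psi_X=\sum_k\psi^{(k)}e^{2\pi i\langle k,X\rangle}$ over the lattice dual to $L$. If $\langle k,x\rangle=0$, the $k$-th Fourier coefficient of the average above is $\psi^{(k)}x$ for every $R$. Taking $k=0$ gives (7) with $D=\psi^{(0)}$.

For $k\ne0$ we find that $\psi^{(k)}$ vanishes on $k^\perp$, so $k\wedge\psi^{(k)}=0$. Hence the $\mathfrak z$-valued one-form $\psi$ on $\mathfrak v/L$ is closed. It therefore differs from its mean $D$ by an exact form. ∎

The diffeomorphism $(X,U)\mapsto(X,U-\beta(X))$ is $\Delta$-equivariant and sends a velocity $(y,\eta)$ to $(y,\eta-d\beta(y))$. We transport $g'$ and $F$ by it. This leaves $A$ unchanged, and we may now assume that $\psi_X=D$ for all $X$.

Extended by zero on $\mathfrak z$, the map $D$ is a derivation of $\mathfrak n$. By (7) it is almost inner.

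## 6. The derivation is inner

Define a continuous function $r:\Sigma\to\mathbb R$ by
$$r(x)=\langle A_0(x),x\rangle .$$

**Lemma 4.** *For all $x\in\Sigma$, $Z\in\mathfrak z$ and $\tau\in\mathbb R$,*
$$r(e^{\tau j(Z)}x)-r(x)=\int_0^\tau\langle Z,De^{sj(Z)}x\rangle\,ds. \tag{8}$$

*Proof.* By rescaling we may assume $|Z|=1$ and $\tau>0$. Put $x_s=e^{sj(Z)}x$. For $0<\varepsilon<1$ let $\kappa=\sqrt{1-\varepsilon^2}$.

Consider a geodesic of $(N,g)$ with initial velocity $(\kappa x,\varepsilon Z)$. By Fact 2, its velocity at time $t$ is $(\kappa x_{\varepsilon t},\varepsilon Z)$. Let $A(t)$ be the value of $A$ along this orbit. The velocity is within $2\varepsilon$ of $(x_{\varepsilon t},0)$, so uniform continuity of $A$ gives
$$|A(t)-A_0(x_{\varepsilon t})|\le\omega(\varepsilon)\quad\text{for all }t, \tag{9}$$
where $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.

By (1), the $\mathfrak v$-component of the velocity of the image geodesic is $y=\kappa x_{\varepsilon t}+\dot A$. That geodesic has unit $g'$-speed, so $|y|\le1$ by (5). Therefore
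$$\langle\dot A,x_{\varepsilon t}\rangle=\langle y,x_{\varepsilon t}\rangle-\kappa\le1-\kappa\le\varepsilon^2 .$$
Using (7) and (9), we obtain
$$\begin{aligned}
\frac{d}{dt}\langle A(t),x_{\varepsilon t}\rangle
&=\langle\dot A,x_{\varepsilon t}\rangle+\varepsilon\langle A(t),j(Z)x_{\varepsilon t}\rangle\\
&\le\varepsilon^2+\varepsilon\langle Z,Dx_{\varepsilon t}\rangle+\varepsilon\,\|j(Z)\|\,\omega(\varepsilon).
\end{aligned}$$

Integrate over $0\le t\le\tau/\varepsilon$ and use (9) at the two endpoints:
$$r(x_\tau)-r(x)\le\int_0^\tau\langle Z,Dx_s\rangle\,ds+\tau\varepsilon+\bigl(2+\tau\|j(Z)\|\bigr)\,\omega(\varepsilon).$$
Letting $\varepsilon\to0$ proves the inequality $\le$ in (8).

Now apply this inequality with $(x_\tau,-Z)$ in place of $(x,Z)$. It gives
$$r(x)-r(x_\tau)\le-\int_0^\tau\langle Z,Dx_{\tau-s}\rangle\,ds,$$
which is the opposite inequality. ∎

The right side of (8) is linear in $x$. We can therefore replace $r$ by its orthogonal projection onto the linear functions, since this projection commutes with rotations.

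**Lemma 5.** *There is $a\in\mathfrak v$ such that $Dx=[x,a]$ for all $x\in\mathfrak v$.*

*Proof.* Let $\mu$ be the rotation-invariant probability measure on $\Sigma$. It satisfies $b\int\langle w,x\rangle x\,d\mu(x)=w$ for all $w\in\mathfrak v$. Set
$$a=b\int_\Sigma r(x)\,x\,d\mu(x).$$
Multiply (8) by $bx$ and integrate over $\Sigma$. With $D^*:\mathfrak z\to\mathfrak v$ the adjoint of $D$, rotation invariance gives
$$e^{-\tau j(Z)}a-a=\int_0^\tau e^{-sj(Z)}D^*Z\,ds .$$
Differentiating at $\tau=0$ yields $D^*Z=-j(Z)a$. Hence
$$\langle Z,Dx\rangle=-\langle j(Z)a,x\rangle=\langle Z,[x,a]\rangle$$
for all $Z$ and $x$. ∎

Right translation by $\exp(-a)$ commutes with $\Delta$. By (1) and Lemma 5, it sends a velocity $(y,\eta)$ to $(y,\eta-Dy)$. We transport $g'$ and $F$ by it and relabel $W$. The metric now has the form
$$|(y,\eta)|_{g'}^2=|y|^2+W_X(\eta), \tag{10}$$
and (6) still holds with bounded $A$ and $B$.

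## 7. The metric on the fibres

**Lemma 6.** *For all $X$ and $Z$ we have $W_X(Z)\le|Z|^2$. That is, $g'\le g$.*

*Proof.* Normalize $Z\neq0$ so that $\max_XW_X(Z)=1$, and let the maximum be attained at $X_0$. We must show that $|Z|\ge1$.

The translations by $tZ$ are generated by a $g'$-Killing field $K$ with $|K|_{g'}^2=W_X(Z)$. Since $\nabla_KK=-\frac12\operatorname{grad}|K|^2$, the curve $t\mapsto(X_0,tZ)$ is a unit speed $g'$-geodesic.

Under $F^{-1}$ it corresponds to a unit speed $g$-geodesic $(X(t),U(t))$, with velocity $(x(t),\zeta)$, say. By (6), both $X(t)$ and $U(t)-tZ$ are bounded. Taking the time average of (2) gives $2\langle\zeta,Z\rangle=1+|\zeta|^2$. Equivalently,
$$|Z|^2=1+|Z-\zeta|^2\ge1. \qquad ∎$$

**Lemma 7.** *We have $g'=g$.*

*Proof.* Let
$$E=\{\zeta\in\mathfrak z:\ W_X(\zeta)=|\zeta|^2\text{ for all }X\}.$$
By Lemma 6, $E$ is the common null space of a family of positive semidefinite forms, so it is a linear subspace. We must show that $E=\mathfrak z$.

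Let $\gamma\in\Gamma\cap\mathfrak z$ be nontrivial. For either metric, the displacement function $n\mapsto\operatorname{dist}(n,\gamma n)$ is $\Gamma$-invariant, so it attains a positive minimum. This minimum equals
$$\min\{t>0:\ \varphi^tu=\gamma u\text{ for some unit vector }u\}.$$
Indeed, every such $t$ bounds a displacement from above. Conversely, a segment realizing the minimal displacement meets its $\gamma$-translate without a corner, since otherwise its midpoint would have smaller displacement. As $F$ is an equivariant conjugacy, the minimum is the same for $g$ and $g'$. Call it $\ell$.

Since $\gamma$ is central, its $g$-displacement is constant, so $\ell=\operatorname{dist}_g(e,\gamma)$. Let $\sigma:[0,\ell]\to N$ be a minimizing unit speed $g$-geodesic from $e$ to $\gamma$, with velocity $(x(t),\zeta)$. For each $n\in N$, the curve $n\sigma$ joins $n$ to $\gamma n$. Thus
$$\ell\le\operatorname{length}_{g'}(n\sigma)\le\operatorname{length}_g(n\sigma)=\ell .$$
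Since $g'\le g$, the two speeds of $n\sigma$ agree at every time. Evaluating at $t=0$ and varying $n$, we see from (10) that $\zeta\in E$.

Now integrate (2) along $\sigma$. Its $\mathfrak v$-coordinate vanishes at both ends, so
$$2\langle\zeta,\gamma\rangle=\ell(1+|\zeta|^2)\ge\ell .$$
As $\zeta\in E$ and $|\zeta|\le1$, we conclude that
$$\operatorname{dist}_g(e,\gamma)\le2\,|\operatorname{pr}_E\gamma|\qquad\text{for all }\gamma\in\Gamma\cap\mathfrak z, \tag{11}$$
where $\operatorname{pr}_E$ is the orthogonal projection onto $E$.

If $E\ne\mathfrak z$, infinitely many points of the lattice $\Gamma\cap\mathfrak z$ lie within a fixed Euclidean distance of the orthogonal complement of $E$ in $\mathfrak z$. By (11) they lie in a bounded subset of $N$. This contradicts the discreteness of $\Gamma$. ∎

**Proof of Theorem B.** All the identifications made in Sections 4–6 are $\Gamma$-equivariant diffeomorphisms. By Lemma 7, their composite is an isometry between $N$ and $Y$. It descends to the required isometry $M\to M'$. ∎

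**Proof of Theorem A.** Let $M'=\Gamma'\backslash N'$. The conjugacy gives $\Gamma'\cong\Gamma$, so $N'\cong N$ by Fact 1. The centre of $N'$ acts isometrically and locally freely on $M'$. Hence $\dim\operatorname{Isom}(M')\ge\dim\mathfrak c$, and Theorem B applies. ∎

## 8. Complements

### Infranilmanifolds

An *infranilmanifold* is a closed manifold $\Pi\backslash N$, where $\Pi$ acts freely by isometries and contains a lattice of $N$ with finite index.

**Corollary C.** *Let $M=\Pi\backslash N$ be an infranilmanifold with $N$ two-step. Let $M'$ be a closed connected Riemannian manifold that is an infranilmanifold, or has a finite cover with at least $\dim\mathfrak c$ linearly independent Killing fields. If the geodesic flows are $C^0$-conjugate, then $M$ and $M'$ are isometric.*

*Proof.* Identify $\pi_1(M')$ with $\Pi$ by the conjugacy. Theorem A or B applies to the covers corresponding to a suitable lattice $\Gamma\subset N$ that is normal of finite index in $\Pi$. So $M$ and $M'$ are the quotients of $N$ by two isometric actions $\rho,\rho'$ of $\Pi$ that agree on $\Gamma$. For $s\in\Pi$, the isometry $k(s)=\rho'(s)\rho(s)^{-1}$ commutes with $\Gamma$.

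By Wolf's theorem [W], every isometry of $N$ has the form $n\mapsto n_0\theta(n)$, where $\theta$ is an orthogonal automorphism. If it commutes with $\Gamma$, then $\theta$ is conjugation by $n_0^{-1}$ on $\Gamma$, and hence on $N$. So $\theta$ is both unipotent and orthogonal. Therefore $\theta=\mathrm{id}$ and $n_0\in\mathfrak c$.

Thus $k$ is a cocycle of the finite group $\Pi/\Gamma$ with values in the real vector space $\mathfrak c$. Every such cocycle is a coboundary, so a central translation conjugates $\rho$ to $\rho'$. ∎

### Continuity at horizontal vectors is essential

Suppose $j(Z)$ is invertible for every $Z\ne0$. Then $[x,\mathfrak v]=\mathfrak z$ for all nonzero $x\in\mathfrak v$, so every linear map $D:\mathfrak v\to\mathfrak z$ is almost inner. As in [SV], a transitive action gives an example. Take $\mathfrak z=\mathfrak{su}(2)$ acting on $\mathfrak v=\mathbb C^2$. These maps $D$ form a space of dimension 12, while the inner ones form a space of dimension 4.

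Let $g_D$ be the left-invariant metric $|y|^2+|\eta-Dy|^2$. When $D$ is not inner, the metrics $g_{tD}$ form a nontrivial isospectral deformation of $M$ [GW]. The geodesics of $g_D$ are the curves with velocity $(x,\zeta+Dx)$, where $\zeta$ is constant and $\dot x=j(\zeta)x$. By (1), the map
$$(n,x,\zeta)\longmapsto\bigl(n\cdot(0,Dj(\zeta)^{-1}x),\;x,\;\zeta+Dx\bigr)$$
is a $\Gamma$-equivariant real-analytic conjugacy between the flows of $g$ and $g_D$ away from the horizontal vectors.

So Theorem A fails for conjugacies defined only on an open dense invariant set of full measure. Conjugacies on open dense sets were found earlier by Kuwabara; see the introduction of [GM].
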